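\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\bL}{\bar{\Lambda}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\FDR}{FDR}
\DeclareMathOperator{\Rec}{Rec}

\title{GGM rank filter: False Discovery Rate Control for Gaussian Graphical Models in Any Dimension, and Its Exact Cost in Power}
\author{Claude}
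\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The GGM knockoff filter of Li and Maathuis controls the finite sample false discovery rate (FDR) for every $p\times p$ precision matrix, provided that the sample size satisfies $n\ge 2p$. We give a procedure with the same guarantee and no relation between $n$ and $p$, together with a directional version, and we determine how much power the guarantee allows. Let $n/p\to\kappa>0$, and consider sparse graphs whose edges lie above the sharp detection boundary. At FDR level $q$, the minimax probability of recovering almost all of the graph tends to one if $\kappa\ge1$, and to
$\Phi\big(\Phi^{-1}(q)+\sqrt{(-\kappa-\log(1-\kappa))/2}\big)$
if $\kappa<1$. Our procedure attains this limit. A finer formula expresses the optimal power at a given graph through the fraction of its edges that a perturbation of rank $r$ can cancel. Denser graphs can need fewer samples: for $d$-regular graphs with generic weights and $1\ll d\le p^{1/10}$, consistent recovery under the guarantee is possible if and only if $n\gg p/d$.
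\end{abstract}

\section{Introduction}

A Gaussian graphical model records which pairs of variables remain dependent once all other variables are given. Let the rows of $X\in\R^{n\times p}$ be independent draws from $\mathcal N_p(0,\Sigma)$, and let $\Omega=\Sigma^{-1}$. The graph has nodes $[p]=\{1,\dots,p\}$, and its edge set $E$ consists of the pairs $e=\{i,j\}$, $i\neq j$, with $\Omega_e:=\Omega_{ij}\ne0$. Fix $q\in(0,1)$. We call a possibly randomized estimator $\hE$ \emph{valid} if
\begin{equation}\label{eq:valid}
\FDR=\E_\Omega\bigg[\frac{|\hE\setminus E|}{|\hE|\vee1}\bigg]\le q
\qquad\text{for every positive definite }\Omega .
\end{equation}
In the \emph{directional} problem each edge carries a sign, which for $e\in E$ is the sign of $\Omega_e$. An edge reported with the wrong sign then counts as false. Directional validity implies validity.

The known ways to achieve \eqref{eq:valid} are designed for $n\ge p$. One can apply the Benjamini--Yekutieli (BY) correction \cite{BY} to tests of partial correlations \cite{DP}. The uncorrected Benjamini--Hochberg (BH) procedure \cite{BH} has no general guarantee, and it can fail for correlated two-sided Gaussian tests \cite{Dob,Lei}. Li and Maathuis \cite{LM} coupled node-wise fixed-X knockoffs \cite{BC} through a global choice of thresholds, and proved \eqref{eq:valid} for $n\ge2p$. Their suggested extension to high dimensions requires a screening step that misses no edge. They also note that their method is unsuitable for very sparse graphs, and they leave directional control and a power analysis open. The conditional calibration of Fithian and Lei \cite{FL} applies to partial correlation tests and uniformly improves on BY. For $p>n$, the guarantees in \cite{Liu,Zhou,Dai} rely on sparsity and regularity conditions, and the method of \cite{Koka} works at a self-estimated level.

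There are also negative results. Eldan \cite{Eldan} showed that estimating one entry of an unrestricted precision matrix takes a number of samples proportional to $p$. Related obstructions appear in \cite{WKR,SP}. These results do not give the best power of a valid procedure. They also concern one prescribed edge, whereas the FDR is an average over edges.

The empty graph is always valid, so removing the condition $n\ge2p$ has content only together with a statement about power. We measure power by the probability of almost complete recovery,
\[
\Rec_\Omega(\hE)=\PP_\Omega\big(|\hE\,\triangle\, E|\le |E|/\log p\big).
\]
The usual average power is at least $(1-1/\log p)\Rec_\Omega(\hE)$. We make three contributions.

First, we propose the GGM rank filter, which is valid in any dimension and has a directional version (Theorem~\ref{thm:valid}). It examines the output of an arbitrary graph estimator. The part of $\Omega$ that the data cannot estimate is a positive semidefinite matrix of unknown rank, and the filter tests that rank.

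Second, we find the optimal power of valid procedures when $n/p\to\kappa$, with exact constants (Theorems~\ref{thm:power} and~\ref{thm:converse}, Corollary~\ref{cor:minimax}). For $\kappa\ge1$ the filter reaches the detection boundary of unrestricted estimators. This is an improvement in the classical range too: at $n=2p$, BH, BY and their calibrated versions need squared partial correlations twice as large (Proposition~\ref{prop:old}). For $\kappa<1$ the minimax power is an explicit number strictly between $q$ and $1$.

Third, we show that the barrier at $n=p$ disappears for denser graphs with generic weights. For degree $d$ the threshold is of order $p/d$, which can be polynomially smaller than $p$ (Theorem~\ref{thm:generic}).

Several ingredients are borrowed. Our impossibility proofs develop Eldan's idea of hiding a random degenerate direction. The log-determinant statistic and its normal limit are studied in \cite{Bai}. The constant $\mu(\kappa)$ below is the one in the power envelope for sphericity tests of Onatski, Moreira and Hallin \cite{OMH}, evaluated at a spike of modulus one. Selecting on one sample and checking on another goes back at least to \cite{WR}, and bounding an estimator's error by an unbiased estimate of its square is standard for honest confidence sets \cite{RV}. The detection boundary has the form known for sparse sequences \cite{ACR}, and our cancellation profile is a variant of matrix rigidity \cite{Val}.

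Section~\ref{sec:recap} recalls the earlier procedures. Section~\ref{sec:filter} defines the filter, Section~\ref{sec:power} treats power, and Section~\ref{sec:disc} discusses limitations. All proofs are in the supplementary material.

\section{Recap: Finite sample procedures in low dimensions}\label{sec:recap}

The GGM knockoff filter \cite[Theorem~1]{LM} is valid for $n\ge2p$. Its thresholds satisfy constraints involving a pair $(a,c_a)\in\{(1,1.93),(0.01,102)\}$. These force any nonempty output to have at least $ac_ap/(2q)\ge p/2$ edges.

For $n\ge p$, let $S_{-e}$ denote the entries of $X^TX$ outside the pair $e$. If $\Omega_e=0$, the sample partial correlation of $e$ has a known law and is independent of $S_{-e}$. Applied to the resulting p-values, BH and BY therefore satisfy
\begin{equation}\label{eq:level}
\PP_\Omega\big(e\in\hE,\ |\hE|\le k\,\big|\,S_{-e}\big)\le qk\Big/\binom p2
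\qquad\text{for all }k\ge1,\text{ whenever }\Omega_e=0 .
\end{equation}
So do the unweighted procedures dBH and dBY of \cite{FL}, which are calibrated so that the conditional mean of $1\{e\in\hE\}/(|\hE|\vee1)$ is at most $q/\binom p2$.

\section{GGM rank filter}\label{sec:filter}

We write $\|\cdot\|$ for the operator or Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm and $\ip{\cdot}{\cdot}$ for its inner product. The $\alpha$-quantile of $\chi^2_k$ is $\chi^2_k(\alpha)$.

The hyperparameters are $\Lambda\ge2$, $\delta\in(0,1/(5\Lambda)]$, an integer $1\le m<n/4$, and \emph{caps} $f_1,f_2,\ldots\in(0,1]$. The simplest choice is $f_r=1$ for all $r\geq 1$. Put
\[
\beta=\frac q{4\Lambda},\quad f_0=q'=q-4\beta,\quad \bL=\Lambda\Big(1+\frac pn\Big),\quad
\sigma^2=\frac{2\bL^2}m,\quad \nu=3\Lambda\bL^2\Big(\frac1{\sqrt m}+\frac{\sqrt p}m\Big).
\]
Split the rows of $X$ into blocks $X_0,X_1,X_2,X_3$ of sizes $2m$, $n_1=n-4m$, $m$ and $m$. A \emph{learner} is any rule that computes a positive definite guess $A$ of $\Omega$ from $X_0$, and a candidate edge set $E_0$ with signs $\varsigma_e$ from $(X_0,X_1)$.

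\subsection{Edge-wise intervals up to a low rank term}

For $k=1,2,3$, let $Y_k=X_kA^{1/2}$. Given $X_0$, its rows have covariance
\[
\Gamma=A^{1/2}\Sigma A^{1/2}=I+H .
\]
For $k=2,3$, let $S_k=Y_k^TY_k/m$ and $H_k=S_k-I$. Let $r(\Gamma)$ be the number of eigenvalues of $\Gamma$ below $1/\Lambda$.

With $e_1,\dots,e_p$ the standard basis, define the unit vectors $u_i=A^{1/2}e_i/\sqrt{A_{ii}}$. For $e=\{i,j\}$ we have $\theta_e:=\Omega_e/\sqrt{A_{ii}A_{jj}}=u_i^T\Gamma^{-1}u_j$. In the identity $\Gamma^{-1}=I-H+H\Gamma^{-1}H$, split the last term according to whether the eigenvalues of $\Gamma$ lie below $1/\Lambda$. This gives
\begin{equation}\label{eq:decomp}
\big|\theta_e-L^*_e-u_i^T(I-H)u_j\big|\le\tfrac\Lambda2\big(\|Hu_i\|^2+\|Hu_j\|^2\big)
\qquad\text{for all }e,
\end{equation}
with a single $L^*\in\cM_{r(\Gamma)}$. Here $\cM_r$ is the set of positive semidefinite $p\times p$ matrices of rank at most $r$. We estimate the center and the radius in \eqref{eq:decomp} by
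\[
D_e=u_i^T(I-H_2)u_j,\qquad
b_e=\tfrac\Lambda2\big(u_i^TH_2H_3u_i+u_j^TH_2H_3u_j\big)+\nu/\sqrt\beta .
\]
If $r(\Gamma)=r$, the fraction of false candidates should then be at most about
\begin{equation}\label{eq:Fhat}
\hF_r=\max_{L\in\cM_r}\big|\{e\in E_0:|D_e+L_e|\le b_e\}\big|\big/|E_0| .
\end{equation}
In the directional version, the condition in \eqref{eq:Fhat} is replaced by $\varsigma_e(D_e+L_e)\le b_e$.

\subsection{Testing the rank}

Three preliminary checks guard against a large $\Gamma$. We require $m\delta^2q\ge8$ and
\begin{equation}\label{eq:checks}
\|Y_1^TY_1\|\le\bL\chi^2_{n_1}(q),\qquad \ip{S_2}{S_3}\le2p,\qquad \tr S_2\le(1+\delta)p .
\end{equation}

When $n\le p$, even a good learner leaves an error $H$ that is too large to ignore. Most of this error lies in a known subspace. Let $\cL$ consist of the matrices $A^{-1/2}BA^{-1/2}$ of trace zero, where $B$ is symmetric and supported on $E_0$ and the diagonal. If $|E_0|>p^{3/2}$, let $\cL=\{0\}$ instead. Let $\Pi$ be the orthogonal projection onto $\cL$, write $B^\perp=B-\Pi B$, and put
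\[
K=\tfrac12\ip{\Pi H_2}{\Pi H_3},\qquad J=\ip{H_2^\perp}{H_3^\perp}.
\]
A rough upper confidence bound for $r(\Gamma)$ is
\begin{equation}\label{eq:rhat}
\hat r=\begin{cases}
0&\text{if }\lambda_{\min}(Y_1^TY_1)\ge\chi^2_{n_1}(1-\beta)/\Lambda,\\
13J_++200p/(m\beta)&\text{otherwise, if }\|\Pi H_2\|\le\delta-\sigma/\sqrt\beta .
\end{cases}
\end{equation}

Ranks up to $\hat r$ need a sharper test. Let $\varphi(x)=x-1-\log x$ and
\[
N=n_1\wedge\lfloor(1-1/\Lambda)p\rfloor,\qquad y=N/p,\qquad g=\varphi\big((1-y+2/\Lambda)\wedge1\big).
\]
Let $Y$ consist of the first $N$ rows of $Y_1$, and let $T=\tr\varphi(YY^T/p)$. If $\Gamma=I$, then $YY^T$ is standard Wishart and $T$ has a known law $\mathcal T_{N,p}$. Denote its $\alpha$-quantile by $t_{N,p}(\alpha)$, with $t_{N,p}(\alpha)=-\infty$ for $\alpha\le0$. Each small eigenvalue of $\Gamma$ raises $T$ by at least about $g$, while the learner's error raises it by about $y^2K$. We therefore \emph{reject rank $r$} if
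\begin{equation}\label{eq:test}
T\le t_{N,p}(q'/f_r-\varepsilon_r)+(1-4\delta)(rg+y^2K_+)-4r\delta,
\end{equation}
where $\varepsilon_r=32\bL^4\delta^{-2}(r^2p/N^2+1/m+p^{3/2}/m^2)$.

\subsection{Finite sample FDR and directional FDR guarantees}

\begin{algo}[\textbf{GGM rank filter}]\label{alg}\ \\
\textbf{Input:} $X$, $q$, the hyperparameters and a learner. \textbf{Output:} an edge set $\hE$.\\
\textbf{Step 1.} Run the learner. Return $\emptyset$ if $E_0=\emptyset$, if $m\delta^2q<8$, or if \eqref{eq:checks} fails.\\
\textbf{Step 2.} Compute $\hat r$. Return $\emptyset$ if neither case of \eqref{eq:rhat} applies.\\
\textbf{Step 3.} Return $E_0$ if, for every integer $0\le r\le\hat r$, we have $\hF_r\le f_r$ and, in case $f_r>q'$, rank $r$ is rejected. Otherwise return $\emptyset$.
\end{algo}

The maximization in \eqref{eq:Fhat} is trivial for $r=0$ and can be skipped whenever $f_r=1$.

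\begin{theorem}[\textbf{Finite sample FDR control in any dimension}]\label{thm:valid}
Let $n\ge5$, $p\ge2$ and $q\in(0,1)$. For every learner, all hyperparameters and every positive definite $\Omega$, Algorithm~\ref{alg} has $\FDR\le q$. Its directional version has directional FDR at most $q$.
\end{theorem}

\section{Optimal power under FDR control}\label{sec:power}

\subsection{Setting and choice of the learner}\label{sec:learner}

Limits are taken as $p\to\infty$. The quantities $n,s,d,\Omega$ may depend on $p$, while $q$, $\tau>0$ and $M>1$ are fixed. Let $\Theta=\Theta(s,d,\tau,M)$ be the set of $\Omega$ with eigenvalues in $[1/M,M]$, exactly $s\ge1$ edges, maximum degree at most $d$, and
\[
n\,\frac{\Omega_{ij}^2}{\Omega_{ii}\Omega_{jj}}\ge2\tau\log(p^2/s)\qquad\text{for all }\{i,j\}\in E .
\]
We use $\Theta$ only to measure power. Validity always refers to all precision matrices. Our main regime is
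\begin{equation}\label{eq:regime}
n/p\to\kappa\in(0,\infty],\qquad
d\le(\log p)^M\ \text{ if }\kappa\le1,\qquad d\le\sqrt p/(\log p)^3\ \text{ if }\kappa>1 .
\end{equation}

The default learner combines CLIME \cite{CLL}, debiasing \cite{JG} and step-up thresholding \cite{BH}. For a block of $k$ rows of $X$ with sample covariance $S$, put $\lambda_k=(\log p)/\sqrt k$. Let $\hat a_i$ minimize $\|a\|_1$ subject to $\|Sa-e_i\|_\infty\le\lambda_k$, with $\hat a_i=0$ if this is infeasible, and set
\begin{equation}\label{eq:debias}
\widetilde\Omega_{ij}=\hat a_i^Te_j+\hat a_j^Te_i-\hat a_i^TS\hat a_j .
\end{equation}
Compute \eqref{eq:debias} on the first half of $X_0$, and set all entries of modulus below $\lambda_m$ to zero. Call the result $A'$, replacing it by $I$ if it is not positive definite. With $S'$ the sample covariance of the second half, let $A=pA'/\ip{A'}{S'}$. Next compute \eqref{eq:debias} on $X_1$, and put
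\[
z_e=\sqrt{n_1}\,\widetilde\Omega_{ij}\big/\sqrt{A_{ii}A_{jj}},\qquad
w_k=(1+\vartheta)\sqrt{2\log(p^2/k)},\qquad\vartheta=(\log p)^{-1/4}.
\]
Let $\hat k$ be the largest $k\le p^{3/2}$ such that at least $k$ pairs have $|z_e|\ge w_k$. Take $E_0=\{e:|z_e|\ge w_{\hat k}\}$ with the signs of the $z_e$, or $E_0=\emptyset$ if there is no such $k\geq1$.

The default hyperparameters are $\Lambda=8\vee\log\log p$, $m=\lfloor n/\Lambda\rfloor$ and $\delta=(5\Lambda)^{-1}\wedge e^{-\sqrt{\log p}}$. None of these choices uses $s$, $d$, $\tau$ or $M$.

\subsection{The exact power for proportional sample sizes}

For $\eta\in[0,1)$, define the \emph{cancellation profiles}
\begin{align*}
F_r(\Omega,\eta)&=\max_{L\in\cM_r}\big|\{e\in E:|\Omega_e+L_e|\le\eta|\Omega_e|\}\big|\big/|E|,\\
F_r^\pm(\Omega)&=\max_{L\in\cM_r}\big|\{e\in E:\Omega_eL_e<0\}\big|\big/|E| .
\end{align*}
The second depends only on the signed graph. Let $\Phi$ be the standard normal distribution function. For $f=(f_r)_{r\ge1}$ and $\kappa\in(0,1)$, put
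\begin{equation}\label{eq:pi}
\pi(\kappa,q,f)=\inf_{r\ge1}\Phi\Big(\Phi^{-1}(q/f_r)+r\mu(\kappa)\Big),\qquad
\mu(\kappa)=\sqrt{\frac{-\kappa-\log(1-\kappa)}2},
\end{equation}
where terms with $f_r\le q$ equal one. For $\kappa\ge1$, put $\pi(\kappa,q,f)=1$.

\begin{theorem}[\textbf{Power of the GGM rank filter}]\label{thm:power}
Assume \eqref{eq:regime} and $\Omega\in\Theta$ with $\tau>1$. Fix $\eta\in(0,1)$ and caps $f$, all but finitely many equal to one. Suppose that $\limsup F_r(\Omega,\eta)<f_r$ for each $r\ge1$ with $f_r<1$. Then Algorithm~\ref{alg} with the default choices satisfies
\[
\liminf\Rec_\Omega(\hE)\ge\pi(\kappa,q,f).
\]
The same holds in the directional problem, with $F_r^\pm(\Omega)$ in place of $F_r(\Omega,\eta)$.
\end{theorem}

\begin{theorem}[\textbf{Matching bound for all valid procedures}]\label{thm:converse}
Let $n/p\to\kappa\in(0,1)$. Let $\Omega$ be any sequence of precision matrices whose edge sets are nonempty and touch $o(p)$ nodes. If $\liminf F_r(\Omega,0)\ge f_r\geq 0$ for every $r\ge1$, then every sequence of valid procedures satisfies
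\[
\limsup\Rec_\Omega(\hE)\le\pi(\kappa,q,f).
\]
The same holds in the directional problem, with $F_r^\pm(\Omega)$ in place of $F_r(\Omega,0)$.
\end{theorem}

Consider a sequence $\Omega$ covered by both theorems, with $F_r^\pm(\Omega)\to f_r$ for every $r$. Taking caps slightly above $f_r$ for $r\le r_0$, with $r_0$ large, shows that \eqref{eq:pi} is the exact optimal power in the directional problem. For the ordinary FDR the same is true whenever $\lim F_r(\Omega,0)=\lim_{\eta\downarrow0}\limsup F_r(\Omega,\eta)=f_r$.

For example, a forest has $f_1=1$, because $v_iv_j=-\Omega_{ij}$ can be solved along each tree. Disjoint triangles with positive $\Omega_e$ have $f_1=2/3$ and $f_2=1$: three real numbers cannot have pairwise negative products, but three planar vectors at angles of $120^\circ$ can have any negative inner products. Their optimal power is the smaller of $\Phi(\Phi^{-1}(3q/2)+\mu(\kappa))$ and $\Phi(\Phi^{-1}(q)+2\mu(\kappa))$.

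\begin{corollary}[\textbf{Minimax power}]\label{cor:minimax}
Assume \eqref{eq:regime} and $s=o(pd)$. In both the ordinary and the directional problem,
\[
\lim_{p\to\infty}\ \sup_{\hE\text{ valid}}\ \inf_{\Omega\in\Theta}\Rec_\Omega(\hE)=
\begin{cases}
0&\text{if }\tau<1,\\
\Phi\big(\Phi^{-1}(q)+\mu(\kappa)\big)&\text{if }\tau>1,\ \kappa<1,\\
1&\text{if }\tau>1,\ \kappa\ge1 .
\end{cases}
\]
The default filter with $f_r=1$ for all $r\geq1$ attains the limit. For $\tau<1$ the limit is zero even without the requirement of validity.
\end{corollary}

At $q=0.2$ the middle expression is about $0.30$, $0.50$ and $0.69$ for $\kappa=0.5$, $0.9$ and $0.99$.

For a graph $E$ with $s$ edges and maximum degree at most $d$, let $\Omega(E)$ have unit diagonal, entries $-\rho$ on $E$ and zeros elsewhere, where $\rho=\sqrt{2\tau\log(p^2/s)/n}$. Under \eqref{eq:regime} we have $d\rho\to0$, so $\Omega(E)\in\Theta$ for large $p$.

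\begin{proposition}[\textbf{Comparison with earlier procedures}]\label{prop:old}
Assume \eqref{eq:regime} and $n\ge p$. If $\tau(1-1/\kappa)<1$, every procedure satisfying \eqref{eq:level} has $\Rec_{\Omega(E)}(\hE)\to0$. If $s<p/4$, the GGM knockoff filter has recovery probability zero, whatever the signal strength.
\end{proposition}

\subsection{Far fewer samples than variables}

Formula \eqref{eq:pi} suggests that a graph is easier when only perturbations of high rank can cancel its edges. The next result makes this precise when $n/p$ may tend to zero.

\begin{theorem}[\textbf{The threshold $n\asymp p/d$}]\label{thm:generic}\
\begin{itemize}
\item[(a)] Let $\Omega$ be any sequence with nonempty edge sets and maximum degree at most $d=o(p)$. Suppose that $n/p\to\kappa\in[0,1)$, $q<(1-\kappa)^2$ and $nd/p=O(1)$. Then every sequence of valid procedures has $\limsup\Rec_\Omega(\hE)<1$. If $nd/p\to0$, the limit superior is at most $q$.
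\item[(b)] Let $E$ be any $d$-regular graph with $1\le d\le p^{1/10}$. Let $\Omega_{ii}=1$ and $\Omega_e=\xi_e/(6d)$ for $e\in E$, where the $\xi_e$ are independent, have densities bounded by one, and satisfy $1\le|\xi_e|\le3$. Run Algorithm~\ref{alg} with $\Lambda=8$, $\delta=1/40$, $m=\lfloor n/8\rfloor$, all caps equal to $q'$, the default $A$, and $E_0$ equal to the off-diagonal support of $A$. If $nd/p\to\infty$, then $\Rec_\Omega(\hE)\to1$ in probability over the weights.
\end{itemize}
\end{theorem}

For the graphs in (b) with $d\to\infty$, and for every $q\in(0,1)$, valid consistent recovery is thus possible if and only if $nd/p\to\infty$.

\section{Discussion}\label{sec:disc}

The guarantee \eqref{eq:valid} needs no relation between $n$ and $p$. For sparse graphs it costs no power to first order once $n\ge(1-o(1))p$. Below that, its cost depends on how many edges a low rank perturbation can cancel.

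We note several limitations. Theorem~\ref{thm:valid} holds in finite samples, but the power results are asymptotic. The explicit constants come from Chebyshev's inequality and are very conservative, so we do not claim that the filter outperforms knockoffs at moderate sizes. The two can be combined, since the FDR of a union of two edge sets is at most the sum of their FDRs. The caps must be fixed in advance, and we know no efficient algorithm for \eqref{eq:Fhat}. Theorem~\ref{thm:generic}(b) is therefore a statement about information, not computation.

Some cases remain open. Theorem~\ref{thm:converse} is restricted to graphs on $o(p)$ nodes. For graphs that touch a positive fraction of the nodes we have the bounds of Theorems~\ref{thm:power} and~\ref{thm:generic}, but not the exact constant in general. We have also not treated the critical value $\tau=1$, or the exact constant for polynomial degrees when $\kappa\le1$.

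\appendix
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

Appendix~\ref{app:aux} collects moment calculations. Appendices~\ref{app:valid} and~\ref{app:power} prove validity and power of the filter, Appendix~\ref{app:converse} proves the bounds for other procedures, and Appendix~\ref{app:generic} proves Theorem~\ref{thm:generic}.

\section{Auxiliary results}\label{app:aux}

\begin{lemma}[\textbf{Variances of the held-out statistics}]\label{lem:var}
Condition on $(X_0,X_1)$ and put $v=\tr\Gamma^2/m$. Then $\E K=\|\Pi H\|_F^2/2$, $\E J=\|H^\perp\|_F^2$, and
\[
\Var(\tr S_2)\le\frac{2(\tr\Gamma)^2}m,\qquad\Var\ip{S_2}{S_3}\le\frac{8(\tr\Gamma^2)^2}m,\qquad\Var J\le4v^2+4v\,\E J .
\]
If $\|\Gamma\|\le\bL$, then for symmetric $B$ and unit vectors $u$,
\[
\Var\ip B{H_2}\le\sigma^2\|B\|_F^2,\quad
\Var(u^TH_2H_3u)\le p\sigma^4+2\sigma^2\bL^2,\quad
\Var K\le\sigma^2\E K+\sigma^4p^{3/2}/2 .
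\]
\end{lemma}

\begin{proof}
On symmetric matrices, $S_k$ has covariance operator $B\mapsto2\Gamma B\Gamma/m$. Its norm is $2\|\Gamma\|^2/m\le2v$, and the trace of its square is at most $4v^2$. Compressing it to a subspace increases neither quantity. The inner product of two independent vectors with common mean $x$ and covariance $C$ has mean $\|x\|^2$ and variance $\tr C^2+2x^TCx$. Apply this to $S_k$, $H_k^\perp$, $H_ku$ and $\Pi H_k$, using $\dim\cL\le2p^{3/2}$.
\end{proof}

\begin{lemma}[\textbf{Random projections}]\label{lem:haar}
Let $p\ge3$, let $P$ be a uniformly random orthogonal projection of rank $N=yp$ in $\R^p$, and let $Q,B$ be symmetric. Then
\[
\E\tr(QPBP)=a_1\ip QB+a_2\tr Q\tr B,\qquad
\Var\tr(QPBP)\le48\|B\|^2\|Q\|_F^2/p,
\]
where $0\le a_2\le1/p$, $y^2\le a_1\le y^2+1/p$ and $a_1+pa_2=y$.
\end{lemma}

\begin{proof}
By invariance, $\E P_{ij}P_{kl}=a_0I_{ij}I_{kl}+a_2(I_{ik}I_{jl}+I_{il}I_{jk})$. This gives the mean with $a_1=a_0+a_2$. The identities $\tr P=\tr P^2=N$ yield $a_2=N(p-N)/(p(p-1)(p+2))$ and $a_1=y^2+(1-2/p)a_2$.

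For the variance, write $P=OP_0O^T$ with $O$ uniform on $SO(p)$. The logarithmic Sobolev inequality \cite[Theorem~5.16]{Meckes} implies $\Var h(O)\le4\,\E\|\nabla h\|_F^2/(p-2)$ for smooth $h$. In a unit skew-symmetric direction $\Delta$, the derivative $\Delta P-P\Delta$ of $P$ has Frobenius norm at most one. The gradient of $\tr(QPBP)$ therefore has norm at most $2\|B\|\|Q\|_F$. Finally, $16/(p-2)\le48/p$.
\end{proof}

\begin{lemma}[\textbf{The law $\mathcal T_{N,p}$}]\label{lem:cgf}
Let $k(u)$ be the cumulant generating function of $T_0\sim\mathcal T_{N,p}$. If $p'=p-2u\ge N+1$, then
\[
k''(u)=2\varphi(1-N/p')+O\Big(\frac N{p'(p'-N)}\Big).
\]
If $N/p\to\kappa\in(0,1)$, then $T_0-\E T_0$ converges to $\mathcal N(0,4\mu(\kappa)^2)$, and the moment generating functions converge too.
\end{lemma}

\begin{proof}
Integrating the Wishart density shows that, up to an affine function of $u$,
\[
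k(u)=\sum_{i=0}^{N-1}\log\mathrm{G}\Big(\frac{p'-i}2\Big)-\frac{Np'}2\log\frac{p'}p,
\]
where $\mathrm G$ is the gamma function. Since $(\log\mathrm G)''(x)=1/x+O(x^{-2})$, we get $k''(u)=\sum_i\{2/(p'-i)+O((p'-i)^{-2})\}-2N/p'$. Comparing the sums with integrals gives the formula. If $N/p\to\kappa$, then $k''\to2\varphi(1-\kappa)=4\mu(\kappa)^2$ locally uniformly.
\end{proof}

We also need a representation of $T$. Given $X_0$, write $Y=Z\Gamma^{1/2}$ with $Z$ standard Gaussian, and put $W=ZZ^T$ and $U=Z^TW^{-1/2}$. Then $U$ is a uniform orthonormal $N$-frame, independent of $W$. Let $P=UU^T$ and $C=U^T\Gamma U$. Since $YY^T=W^{1/2}CW^{1/2}$,
\begin{equation}\label{eq:T}
T=T_0+\tr\varphi(C)+\ip{W/p-I}{C-I},\qquad T_0=\tr\varphi(W/p)\sim\mathcal T_{N,p}.
\end{equation}
Given $U$, the last term of $T$ has mean zero and variance $2\|C-I\|_F^2/p$.

\section{Proof of Theorem \ref{thm:valid}}\label{app:valid}

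We condition on $X_0$ throughout, so that $\Gamma$ and $r=r(\Gamma)$ are fixed. Call $\Gamma$ \emph{regular} if
\[
\|\Gamma\|\le\bL,\qquad\tr\Gamma^2\le4p,\qquad\tr\Gamma\le(1+2\delta)p .
\]

\begin{lemma}[\textbf{Level of the rank test}]\label{lem:test}
Suppose that $\Gamma$ is regular, $r\ge1$ and $f_r>q'$. The probability that both \eqref{eq:test} and $\|\Pi H\|\le\delta$ hold is at most $q'/f_r$.
\end{lemma}

\begin{proof}
We may assume $\varepsilon_r<q'/f_r$, which forces $p\ge3$. We use Chebyshev's inequality in the following form. A variable with mean $x\ge0$ and variance at most $v_1x+v_0$ lies within $\delta(1+x)$ of $x$, except with probability $(v_1/4+v_0)/\delta^2$. Put $\Xi=\tr\varphi(C)$.

\emph{Step 1: the noise.} For $0<x\le\bL$ we have $\varphi(x)\ge(x-1)^2/(2\bL)$. By \eqref{eq:T}, given $U$, the variable $T-T_0$ has mean $\Xi$ and variance at most $4\bL\Xi/p$. Hence, except with probability $\bL/(p\delta^2)$,
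\begin{equation}\label{eq:s1}
T-T_0\ge(1-\delta)\Xi-\delta .
\end{equation}

\emph{Step 2: the small eigenvalues.} Let the columns of $V\in\R^{p\times r}$ be orthonormal eigenvectors of $\Gamma$ with eigenvalues below $1/\Lambda$. By Lemma~\ref{lem:haar}, $\E V^TPV=yI$ and
\[
\E V^TP\Gamma PV\preceq(a_1/\Lambda+a_2\tr\Gamma)I\preceq y(1/\Lambda+1-y+2\delta)I,
\]
because $a_1\le y$ and $pa_2\le y(1-y)$. Every entry of these two random matrices has variance at most $48\bL^2/p$. Both are thus within $\delta y$ of their means in Frobenius norm, except with probability $96r^2\bL^2p/(N^2\delta^2)$. In that case the range of $U^TV$ has dimension $r$, and on it the Rayleigh quotient of $C$ is at most
\[
\frac{1-y+1/\Lambda+3\delta}{1-\delta}\le1-y+1/\Lambda+5\delta\le1-y+2/\Lambda .
\]
So $C$ has at least $r$ eigenvalues that are at most $1-y+2/\Lambda$.

\emph{Step 3: the other eigenvalues.} Let
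\[
\Psi=\max\{\ip QH-\|Q\|_F^2/2:\ Q=Q^T,\ \tr Q=0,\ \|Q\|\le\delta\}\ge0,
\]
and let $Q$ be a maximizer. Comparing $Q$ with $tQ$ for $t<1$ gives $\ip QH\ge\|Q\|_F^2$, so $\|Q\|_F^2\le2\Psi$. By Lemma~\ref{lem:haar}, $G=\tr(QP(H-Q/2)P)$ has mean $a_1\Psi\ge y^2\Psi$ and variance at most $96\bL^2\Psi/p$. Hence $G\ge(1-\delta)y^2\Psi-\delta$, except with probability $24\bL^2p/(N^2\delta^2)$.

Let $h(x)=\max_{|t|\le\delta}(tx-t^2/2)$. Comparing derivatives shows that $\varphi(1+x)\ge(1-\delta)h(x)$ for $x>-1$. Also $h\le\delta$ on $[-1,0]$. Working in an eigenbasis of $C$, we get
\[
\tr h(C-I)\ge\ip{U^TQU}{C-I}-\|U^TQU\|_F^2/2=G .
\]
If $g>0$, each of the $r$ eigenvalues from Step 2 contributes at least $g$ to $\Xi$ and at most $\delta$ to $\tr h(C-I)$. Whether or not $g>0$, it follows that
\begin{equation}\label{eq:s3}
\Xi\ge rg+(1-\delta)G-r\delta\ge rg+(1-\delta)^2y^2\Psi-(r+1)\delta .
\end{equation}

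\emph{Step 4: the correction.} By Lemma~\ref{lem:var}, $K_+\le(1+\delta)\|\Pi H\|_F^2/2+\delta$, except with probability $(\sigma^2/4+\sigma^4p^{3/2}/2)/\delta^2$. If $\|\Pi H\|\le\delta$, then $\Pi H$ is feasible in the definition of $\Psi$. Thus $\Psi\ge\|\Pi H\|_F^2/2\ge(1-\delta)K_+-\delta$. This comparison is pointwise, so it does not matter that $\Pi$ depends on $Y$.

The four exceptional probabilities sum to at most $\varepsilon_r$. Outside these events, and if $\|\Pi H\|\le\delta$, \eqref{eq:s1} and \eqref{eq:s3} give
\[
T-T_0\ge(1-\delta)^4(rg+y^2K_+)-(r+3)\delta\ge(1-4\delta)(rg+y^2K_+)-4r\delta .
\]
Then \eqref{eq:test} implies $T_0\le t_{N,p}(q'/f_r-\varepsilon_r)$, which has probability $q'/f_r-\varepsilon_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:valid}]
We may assume $m\delta^2q\ge8$. Suppose first that $\Gamma$ is not regular. If $\|\Gamma\|>\bL$, evaluating $Y_1^TY_1$ at a top eigenvector of $\Gamma$ shows that the first check in \eqref{eq:checks} passes with probability at most $q$. If $\tr\Gamma^2>4p$, Lemma~\ref{lem:var} bounds the probability of the second check by $32/m\le q$. If $\tr\Gamma>(1+2\delta)p$, it bounds that of the third by $8/(m\delta^2)\le q$. In each case the conditional FDR is at most $q$.

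Now let $\Gamma$ be regular. Each of the following events has probability at most $\beta$.
\begin{itemize}
\item[(i)] $r\ge1$, and the first condition in \eqref{eq:rhat} holds. To see this, evaluate $Y_1^TY_1$ at a bottom eigenvector of $\Gamma$.
\item[(ii)] $\|\Pi H\|>\delta$ and $\|\Pi H_2\|\le\delta-\sigma/\sqrt\beta$. Given $X_1$, choose a unit vector $x$ with $|x^T(\Pi H)x|>\delta$. Then $x^T(\Pi H_2)x=\ip{\Pi(xx^T)}{H_2}$ has variance at most $\sigma^2$.
\item[(iii)] $\|H^\perp\|_F^2>2J+32p/(m\beta)$. Indeed, given $X_1$, Lemma~\ref{lem:var} shows that $\sqrt{\Var J/\beta}\le\E J/2+4v/\beta$, and $v\le4p/m$.
\end{itemize}
Suppose that $r\ge1$, that none of these events occurs, and that the output is nonempty. Then the second case of \eqref{eq:rhat} applies and $\|\Pi H\|\le\delta\le0.1$. On an $r$-dimensional subspace the Rayleigh quotient of $H$ is at most $-1/2$, so that of $H^\perp$ is at most $-0.4$. Hence $r\le6.25\|H^\perp\|_F^2\le\hat r$, and Step 3 of the algorithm examines the true $r$. For $r=0$ this is always so.

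Call $e\in E_0$ \emph{covered} if $|\theta_e-L^*_e-D_e|\le b_e$. Given $X_1$, Lemma~\ref{lem:var} bounds the $L^2$ norm of $|D_e-\E D_e|+|b_e-\E b_e|$ by $\sigma+\Lambda(\sqrt p\,\sigma^2+\sqrt2\sigma\bL)\le\nu$. By \eqref{eq:decomp} and Markov's inequality, the expected fraction of uncovered candidates is at most $\beta$. A covered false candidate satisfies $|D_e+L^*_e|\le b_e$. In the directional problem it satisfies $\varsigma_e\theta_e\le0$, and hence $\varsigma_e(D_e+L^*_e)\le b_e$. In both cases, covered false candidates make up a fraction at most $\hF_r$ of $E_0$.

If $f_r\le q'$, the conditional FDR is therefore at most $4\beta+q'$. If $f_r>q'$, Lemma~\ref{lem:test} bounds it by $4\beta+f_r\cdot q'/f_r$. Both bounds equal $q$, and we average over $X_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:power}}\label{app:power}

We write ``w.h.p.'' for ``with probability tending to one'', and put $\lambda=\lambda_m$ and $\zeta=\exp(-(\log p)^{2/3})$. The lemmas of this appendix assume that $\Omega$ has eigenvalues in $[1/M,M]$ and maximum degree at most $d$, that $A$ is the default guess, and that
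\[
n\ge p^{9/10},\quad 1\le d\le\sqrt n/(\log p)^3,\quad 8\le\Lambda\le8\vee\log\log p,\quad m=\lfloor n/\Lambda\rfloor,\quad\delta\ge e^{-\sqrt{\log p}} .
\]
For large $p$ this holds in Theorems~\ref{thm:power} and~\ref{thm:generic}(b). It implies $d\lambda\to0$.

Let $S$ be the sample covariance of $k$ draws from $\mathcal N_p(0,\Sigma)$, let $B$ be symmetric, and put $v=\|\Sigma^{1/2}B\Sigma^{1/2}\|_F$. The standard Bernstein bound for Gaussian quadratic forms is
\begin{equation}\label{eq:bern}
\PP\Big(|\ip B{S-\Sigma}|>2v\big(\sqrt{x/k}+x/k\big)\Big)\le2e^{-x}.
\end{equation}
We also use the following bound \cite{DS}. For a standard Gaussian $k\times p$ matrix $Z$, all unit vectors $x$ satisfy $\big|\|Zx\|-\sqrt k\big|\le\sqrt p+t$, except with probability $2e^{-t^2/2}$.

\begin{lemma}[\textbf{The guess $A$}]\label{lem:A}
For a block of size $k\in\{m,n_1\}$, w.h.p.\ $\widetilde\Omega=\Omega-\Omega(S-\Sigma)\Omega+O(d\lambda_k^2)$ entrywise. Moreover, w.h.p.\ the off-diagonal support of $A$ lies between $\{e:|\Omega_e|\ge2\lambda\}$ and $\{e:|\Omega_e|\ge\lambda/2\}$, the checks \eqref{eq:checks} pass, and
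\begin{gather*}
\max_i\|(A-\Omega)e_i\|+\max_i\|Hu_i\|=O(\sqrt d\lambda),\\
\|H\|=O(d\lambda),\qquad\|H\|_F^2=O(pd\lambda^2),\qquad|\tr H|\le\sqrt p\,\lambda .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq:bern}, w.h.p.\ all entries of $S-\Sigma$, $(S-\Sigma)\Omega$ and $\Omega(S-\Sigma)\Omega$ are $O(\sqrt{(\log p)/k})=o(\lambda_k)$. So $\omega_i=\Omega e_i$ is feasible, and $\Delta_i=\hat a_i-\omega_i$ satisfies $\|S\Delta_i\|_\infty\le2\lambda_k$. Minimality of $\|\hat a_i\|_1$ gives $\|\Delta_i\|_1\le2\sqrt{d+1}\|\Delta_i\|$. From
\[
\|\Delta_i\|^2/M-\lambda_k\|\Delta_i\|_1^2\le\Delta_i^TS\Delta_i\le2\lambda_k\|\Delta_i\|_1
\]
and $d\lambda_k\to0$ we obtain $\|\Delta_i\|_1=O(d\lambda_k)$. The first claim follows from
\[
\widetilde\Omega_{ij}=\Omega_{ij}-\omega_i^T(S-\Sigma)\omega_j+\Delta_i^T(e_j-S\omega_j)+\Delta_j^T(e_i-S\omega_i)-\Delta_i^TS\Delta_j .
\]
For $k=m$ the entrywise error is $o(\lambda)$. This gives the support of $A'$, and shows that $A'-\Omega$ has at most $d+1$ nonzero entries per row, each of modulus at most $2\lambda$. Thus $\ip{A'}\Sigma=p(1+O(\sqrt d\lambda))$, while $\ip{A'}{S'-\Sigma}=O_\PP(\sqrt{p/m})$. It follows that $A=(1+O(\sqrt d\lambda))A'$ and $\tr H=O_\PP(\sqrt{p/m})$. The norm bounds hold because $Hu_i=A^{1/2}\Sigma(A-\Omega)e_i/\sqrt{A_{ii}}$, and because $H$ has the same eigenvalues as $\Sigma^{1/2}(A-\Omega)\Sigma^{1/2}$.

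Finally, $n_1\ge n/2$, so w.h.p.\ $\|Y_1^TY_1\|\le(1+o(1))(\sqrt{n_1}+\sqrt p)^2\le5n_1(1+p/n)$. This gives the first check. The other two follow from Lemma~\ref{lem:var}, since $\lambda=o(\delta)$ and $m\delta^2\to\infty$.
\end{proof}

\begin{lemma}[\textbf{The candidate set}]\label{lem:E0}
Under the assumptions of Theorem~\ref{thm:power}, w.h.p.\ $|E_0\setminus E|\le\zeta s$, all but $\zeta s$ edges of $E$ lie in $E_0$ with the correct sign, and every $e\in E\setminus E_0$ has $|\Omega_e|<\lambda/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:A}, w.h.p.\ and uniformly in $e=\{i,j\}$,
\[
z_e=(1+O(\sqrt d\lambda))\bigg(\frac{\sqrt{n_1}\,\Omega_{ij}}{\sqrt{\Omega_{ii}\Omega_{jj}}}+\epsilon_e\bigg)+o(1),\qquad
\epsilon_e=-\frac{\sqrt{n_1}\,\omega_i^T(S-\Sigma)\omega_j}{\sqrt{\Omega_{ii}\Omega_{jj}}} .
\]
Inequality \eqref{eq:bern} applies to $\epsilon_e/\sqrt{n_1}$ with $v\le1$, and with $v^2=1/2$ if $e\notin E$.

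Let $\mathcal V_k$ count the non-edges with $|z_e|\ge w_k$. For $k\le2p^{3/2}$, put $x=(1+\vartheta)\log(p^2/k)$. Then $w_k-\sqrt{2x}\to\infty$ uniformly in $k$. On the event above, $\mathcal V_k$ is therefore bounded by a count whose mean is at most $p^2e^{-x}\le2kp^{-\vartheta/2}$. Since $p^{-\vartheta/2}\log p=o(\zeta)$, Markov's inequality gives w.h.p.\ $\mathcal V_k\le\zeta k/4$ for all powers of two in this range. By monotonicity, $\mathcal V_k\le\zeta k/2$ for all $k\le p^{3/2}$.

Next, $n_1/n\to1$, $\tau>1$ and $s\le pd/2=o(p^{3/2})$. So there is a constant $c>0$ such that each edge with $|\epsilon_e|\le c\sqrt{\log p}$ has $|z_e|\ge w_{\lceil s/2\rceil}$ and the correct sign. By \eqref{eq:bern}, an edge fails this condition with probability at most $2p^{-c'}$ for some $c'>0$. Hence w.h.p.\ at most $\zeta s$ edges fail it, which gives $\hat k\ge\lceil s/2\rceil$ and the second claim. Also $\hat k\le s+\mathcal V_{\hat k}$, so $\hat k\le2s$, which gives the first. Finally, $w_1$ and $\max_e|\epsilon_e|$ are w.h.p.\ $O(\sqrt{\log p})$. Every missed edge thus has $|\Omega_e|=O(\sqrt{(\log p)/n})=o(\lambda)$.
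\end{proof}

\begin{lemma}[\textbf{The held-out statistics}]\label{lem:held}
Suppose that w.h.p.\ $E_0$ contains the off-diagonal support of $A$ and $|E_0|\le p^{3/2}$. Let $\Omega^{\rm out}$ be the restriction of $\Omega$ to $E\setminus E_0$. Then w.h.p.
\begin{align*}
\|H^\perp\|_F&=O\big(\lambda+\sqrt p\,d^{3/2}\lambda^2+\|\Omega^{\rm out}\|_F\big),\\
\|\Pi H_2\|&=O\big(d\lambda+\|H^\perp\|_F+\lambda|E_0\setminus E|^{1/2}\big).
\end{align*}
Suppose instead that $|E_0\triangle E|=o_\PP(|E|)$ and $\nu/\sqrt\beta+\Lambda d\lambda^2=o(\min_{e\in E}|\Omega_e|)$. Then for fixed $\eta\in(0,1)$ we have $\hF_r\le F_r(\Omega,\eta)+o_\PP(1)$, uniformly in $r\ge0$. In the directional problem, $\hF_r\le F_r^\pm(\Omega)+o_\PP(1)$.
\end{lemma}

\begin{proof}
Consider the matrix
\[
A^{-1/2}(A-\Omega+\Omega^{\rm out})A^{-1/2}=H-H^2\Gamma^{-1}+A^{-1/2}\Omega^{\rm out}A^{-1/2}.
\]
Its traceless part lies in $\cL$, because $I=A^{-1/2}AA^{-1/2}$. Hence $\|H^\perp\|_F\le|\tr H|/\sqrt p+O(\|H\|\|H\|_F+\|\Omega^{\rm out}\|_F)$, and Lemma~\ref{lem:A} gives the first bound.

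Write $\Pi(H_2-H)=A^{-1/2}BA^{-1/2}$. Given $(X_0,X_1)$, each $B_{ij}$ is the inner product of $H_2-H$ with a matrix of Frobenius norm $O(1)$. By \eqref{eq:bern}, w.h.p.\ all $|B_{ij}|\le\lambda$. Separating $E_0\setminus E$ from the rest of the support gives $\|B\|\le(d+1)\lambda+\lambda(2|E_0\setminus E|)^{1/2}$. Together with $\|\Pi H\|\le\|H\|+\|H^\perp\|_F$, this proves the second bound.

Given $(X_0,X_1)$, we have $\E D_e-\theta_e=-u_i^TH\Gamma^{-1}Hu_j=O(d\lambda^2)$ and $\E b_e=O(\Lambda d\lambda^2)+\nu/\sqrt\beta$. Both standard deviations are at most $\nu$. So all but $o_\PP(|E|)$ edges of $E$ satisfy $|D_e-\theta_e|+|b_e|\le\eta|\theta_e|$. For such an edge, $|D_e+L_e|\le b_e$ implies $|\theta_e+L_e|\le\eta|\theta_e|$. If its sign is correct, $\varsigma_e(D_e+L_e)\le b_e$ implies $\theta_eL_e<0$. The claims follow, since $\cM_r$ is invariant under rescaling rows and columns by the same positive factors.
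\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
By Lemma~\ref{lem:E0}, w.h.p.\ $|E_0\triangle E|\le3\zeta s\le s/\log p$, also with signs. It remains to find the probability that $E_0$ is returned. Step 1 passes w.h.p.\ by Lemma~\ref{lem:A}. We have $\nu/\sqrt\beta+\Lambda d\lambda^2=O(\Lambda^5/\sqrt n)$, whereas $\min_{e\in E}|\Omega_e|\ge c\sqrt{(\log p)/n}$. Both cancellation profiles vanish at $r=0$. So Lemma~\ref{lem:held} gives w.h.p.\ $\hF_r\le f_r$ for all $r\ge0$.

If $\kappa>1$, then w.h.p.\ $\lambda_{\min}(Y_1^TY_1)\ge cn_1$, while $\chi^2_{n_1}(1-\beta)/\Lambda=o(n_1)$. Thus $\hat r=0$, and $E_0$ is returned.

Let $\kappa\le1$, and let $\widetilde O$ hide powers of $\log p$. Lemmas~\ref{lem:A}--\ref{lem:held} give w.h.p.
\[
\|H\|=\widetilde O(p^{-1/2}),\qquad\|H\|_F+|\tr H|=\widetilde O(1),\qquad\|H^\perp\|_F+\|\Pi H_2\|=\widetilde O(\sqrt\zeta)=o(\delta).
\]
Also $\sigma/\sqrt\beta=o(\delta)$, so Step 2 passes. Lemma~\ref{lem:var} gives $J=O_\PP(\Lambda)$, so w.h.p.\ $\hat r\le\Lambda^3$. It also gives $K=\|H\|_F^2/2+o_\PP(1)$. By Taylor expansion and Lemma~\ref{lem:haar},
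\[
\tr\varphi(C)=\tfrac12\tr(HPHP)+O(\|H\|\|H\|_F^2)=\tfrac12y^2\|H\|_F^2+o_\PP(1).
\]
Hence \eqref{eq:T} becomes $T=T_0+y^2K_++o_\PP(1)$. Since $g\le\log\Lambda$, the terms $\varepsilon_r$, $\delta rg$, $\delta r$ and $\delta K$ tend to zero in probability, uniformly in $r\le\Lambda^3$. For these ranks, \eqref{eq:test} therefore reads
\[
T_0\le t_{N,p}\big(q/f_r-o(1)\big)+rg+o_\PP(1).
\]

If $\kappa<1$, then $y\to\kappa$ and $g\to\varphi(1-\kappa)=2\mu(\kappa)^2$. By Lemma~\ref{lem:cgf}, $T_0$ is asymptotically normal with standard deviation $2\mu(\kappa)$. Only finitely many caps differ from one, so all these inequalities hold with probability at least $\pi(\kappa,q,f)-o(1)$.

If $\kappa=1$, then $1/\Lambda\le1-y\to0$. Put $x=\log(1/(1-y))\to\infty$. Then $g\ge\varphi(3(1-y))=x-O(1)$, while $\Var T_0\le2x+o(1)$ by Lemma~\ref{lem:cgf}. Chebyshev's inequality gives $T_0-t_{N,p}(q/2)=O_\PP(\sqrt x)$, so w.h.p.\ all the inequalities hold.
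\end{proof}

\section{Proofs of Theorem \ref{thm:converse}, Corollary \ref{cor:minimax} and Proposition \ref{prop:old}}\label{app:converse}

The following finite sample inequality shows that the statistic used by the filter also constrains every valid procedure.

\begin{lemma}[\textbf{Hiding a perturbation of rank $r$}]\label{lem:hide}
Let $\Omega$ be positive definite. Partition $[p]$ into sets $\cB$ and $\cZ$ with $z=|\cZ|\ge n+r$, and let $V\in\R^{\cB\times r}$. Let $\psi\ge0$ be a possibly randomized statistic such that $\E_{\Omega'}\psi\le q$ for every positive definite $\Omega'$ with $\Omega'_{\cB\cB}=\Omega_{\cB\cB}+VV^T$. Then
\[
\E_\Omega[\psi\Upsilon]\le q,\qquad\text{where}\quad
\Upsilon=\frac{e^{rT_\cZ/2}}{\E_\Omega e^{rT_\cZ/2}},\quad
T_\cZ=\tr\varphi\big(X_\cZ\Sigma_{\cZ\cZ}^{-1}X_\cZ^T/z\big)\sim\mathcal T_{n,z}.
\]
Here $X_\cZ$ consists of the columns in $\cZ$, and $\Sigma_{\cZ\cZ}^{-1}$ is the inverse of the block $\Sigma_{\cZ\cZ}$.
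\end{lemma}

\begin{proof}
Divide the covariance of the variables in $\cZ$ by $1-r/z$, and keep the conditional law of the other variables. The resulting precision matrix $\Omega^*=(\Sigma^*)^{-1}$ differs from $\Omega$ only in the $\cZ\cZ$ block, by $-(r/z)\Sigma_{\cZ\cZ}^{-1}$. Under $\Omega^*$, the matrix $Z=X_\cZ(\Sigma^*_{\cZ\cZ})^{-1/2}$ is standard Gaussian.

For $t>0$ and $R\in\R^{z\times r}$, let $V_t\in\R^{p\times r}$ equal $V$ on $\cB$ and $t(\Sigma^*_{\cZ\cZ})^{-1/2}R$ on $\cZ$. The hypothesis applies to $\Omega^*+V_tV_t^T$, whose likelihood ratio with respect to $\Omega^*$ is
\[
\ell_{t,R}=\det(I+V_t^T\Sigma^*V_t)^{n/2}\exp\big(-\|tZR+X_\cB V\|_F^2/2\big).
\]
Averaging over a standard Gaussian $R$ gives $\E_{\Omega^*}[\psi\,\E_R\ell_{t,R}]\le q$.

Fix $X$ with $Z$ of rank $n$. Let $U_1$ and $U_2$ be orthonormal bases of the row space of $Z$ and of its complement. Substitute $R=U_1R_1/t+U_2R_2$, which has Jacobian $t^{-nr}$. For fixed $R_1,R_2$ and $t\to\infty$,
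\[
t^{-nr}\det(I+V_t^T\Sigma^*V_t)^{n/2}\to\det(R_2^TR_2)^{n/2},\qquad tZR=ZU_1R_1 .
\]
Fatou's lemma and the Gaussian integral in $R_1$ give
\[
\liminf_{t\to\infty}\E_R\ell_{t,R}\ge c\det(ZZ^T)^{-r/2},\qquad c=\E\det(R_2^TR_2)^{n/2},
\]
where $R_2$ is now standard Gaussian of size $(z-n)\times r$. The moments of Wishart determinants are
\[
c=2^{nr/2}\prod_{j=0}^{r-1}\frac{\mathrm G(\frac{z-j}2)}{\mathrm G(\frac{z-n-j}2)},\qquad
\E_{\Omega^*}\det(ZZ^T)^{-r/2}=2^{-nr/2}\prod_{i=0}^{n-1}\frac{\mathrm G(\frac{z-r-i}2)}{\mathrm G(\frac{z-i}2)},
\]
and their product is one. So $c\det(ZZ^T)^{-r/2}\,d\PP_{\Omega^*}$ is a probability measure. By Fatou's lemma again, $\psi$ has mean at most $q$ under it. Finally, $d\PP_{\Omega^*}/d\PP_\Omega$ is proportional to $\exp(r\tr(X_\cZ\Sigma_{\cZ\cZ}^{-1}X_\cZ^T)/(2z))$. The density of this measure with respect to $\PP_\Omega$ is thus proportional to $e^{rT_\cZ/2}$, and so equals $\Upsilon$.
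\end{proof}

Let $\mathcal A$ be the recovery event $\{|\hE\triangle E|\le|E|/\log p\}$. Suppose that $\Omega_e+(VV^T)_e=0$ on a set $E^*\subseteq E$ of edges inside $\cB$. For a valid procedure, Lemma~\ref{lem:hide} applies to $\psi=|\hE\cap E^*|/(|\hE|\vee1)$ and gives
\begin{equation}\label{eq:key}
\big(|E^*|/|E|-o(1)\big)\,\E_\Omega[\Upsilon1_{\mathcal A}]\le q .
\end{equation}
In the directional problem it suffices that adding $VV^T$ reverses the signs on $E^*$.

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Fix $r$ with $f_r>q$, and let $\cB$ be the set of nodes touched by $E$, so that $n/z\to\kappa$. Let $VV^T$ be the $\cB\cB$ block of a maximizer in $F_r(\Omega,0)$. In the directional problem, take a sufficiently large multiple of a maximizer in $F_r^\pm(\Omega)$. By \eqref{eq:key}, $\limsup\E[\Upsilon1_{\mathcal A}]\le q/f_r$.

Put $b=r\mu(\kappa)$. By Lemma~\ref{lem:cgf}, $\log\Upsilon$ converges in law to $\mathcal N(-b^2/2,b^2)$. For every $c>0$,
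\[
\PP(\mathcal A)\le c\,\E[\Upsilon1_{\mathcal A}]+\E(1-c\Upsilon)_+ .
\]
Take $x=\Phi^{-1}(q/f_r)+b$ and $c=\exp(b^2/2-bx)$. The last term then converges to $\Phi(x)-c\,\Phi(x-b)=\Phi(x)-cq/f_r$. Hence $\limsup\PP(\mathcal A)\le\Phi(x)$, and we minimize over $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minimax}]
Let $\tau>1$. Theorem~\ref{thm:power} with $f_r=1$ for $r\geq1$ holds along every sequence in $\Theta$, and hence uniformly. For the matching bound, let $E$ consist of disjoint cliques of size $d+1$ and a subgraph of one further such clique. It touches at most $2s/d+d+1=o(p)$ nodes. The matrix with all entries equal to $\rho$ has rank one and cancels every edge of $\Omega(E)$. So Theorem~\ref{thm:converse} applies with all $f_r=1$.

Let $\tau<1$ and $\ell=\log(p^2/s)$. Draw $E$ uniformly among the graphs with $s$ edges and maximum degree at most $d$, draw $e$ uniformly from $E$, and draw $X$ from $\Omega(E)$. Let $\mathcal A_e=\{e\in\hE,\ |\hE|\le2s\}$. The average recovery probability is at most $(1+o(1))\PP(\mathcal A_e)$.

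Given $E'=E\setminus\{e\}$, the edge $e$ is uniform on the pairs that can be added to $E'$. At most $2s/d=o(p)$ nodes have degree $d$, so for large $p$ there are at least $p^2/3$ such pairs. Let $\PP'$ be the law of $X$ when the precision matrix has unit diagonal and entries $-\rho$ on $E'$ only. The average of $\PP'(\mathcal A_e)$ over $e$ is at most $6s/p^2=6e^{-\ell}$. All these precision matrices tend to $I$ in operator norm. Under $\Omega(E)$, the log likelihood ratio with respect to $\PP'$ therefore has mean $(1+o(1))n\rho^2/2=(\tau+o(1))\ell$ and variance $O(\ell)$. Truncating it at $(1+\tau)\ell/2$ gives $\PP(\mathcal A_e)\le6e^{-(1-\tau)\ell/2}+o(1)\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:old}]
Fix $e\in E$, and let $\mathcal A_e$ and $\ell$ be as above. By \eqref{eq:level}, $\mathcal A_e$ is a test of $\Omega_e=0$ with conditional level $O(e^{-\ell})$ given $S_{-e}$. The matrix $X^TX$ is sufficient. Given $S_{-e}$, its remaining entry follows a one-parameter exponential family with natural parameter $-\Omega_e$, and the sample partial correlation is increasing in this entry. By the Neyman--Pearson lemma, $\PP(\mathcal A_e)$ is at most the power of the one-sided partial correlation test of the same level.

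The sample partial correlation has the law of the uncentered sample correlation of $n-p+2$ centered Gaussian pairs with correlation $\rho$. Their log likelihood ratio against independence has mean $(\tau(1-1/\kappa)+o(1))\ell$ and variance $O(\ell)$. The truncation argument above gives $\PP(\mathcal A_e)\to0$, uniformly in $e\in E$. Averaging over $e$ proves the first claim. For the second, recovery requires $1\le|\hE|\le2s<p/2$, which the GGM knockoff filter never satisfies.
\end{proof}

\section{Proof of Theorem \ref{thm:generic}}\label{app:generic}

\begin{proof}[Proof of part (a)]
Fix $\gamma\in(\sqrt q,1-\kappa)$. By averaging, some set $\cB$ of $\lfloor\gamma p\rfloor$ nodes contains a fraction at least $\gamma^2-o(1)$ of the edges. Let $E^*$ be the set of these edges, and let $r=2d$.

We choose rows $V_j\in\R^{2d}$, $j\in\cB$, one at a time. We require that $V_i^TV_j=-\Omega_{ij}$ on $E^*$, and that any $d$ or fewer rows are linearly independent. A new row must satisfy at most $d$ independent linear equations, so it ranges over an affine space of dimension at least $d$. Finitely many linear spaces of dimension at most $d-1$ cannot cover that space. Hence the choice is always possible.

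By \eqref{eq:key}, $\E[\Upsilon1_{\mathcal A}]\le q/\gamma^2+o(1)$. Since $z-2r-n\ge cp$ for some $c>0$, Lemma~\ref{lem:cgf} for $\mathcal T_{n,z}$ gives $k''(u)=O(n^2/p^2)$ on $[0,r]$. Therefore
\[
\E\Upsilon^2=\exp\big(k(r)-2k(r/2)+k(0)\big)=\exp\big(O(n^2d^2/p^2)\big).
\]
By the Cauchy--Schwarz inequality, $1-q/\gamma^2-o(1)\le\big(\E\Upsilon^2\cdot\PP(\mathcal A^c)\big)^{1/2}$, which proves the first claim. If $nd/p\to0$, then $\kappa=0$ and $\Upsilon\to1$ in $L^2$. So $\limsup\PP(\mathcal A)\le q/\gamma^2$, and we let $\gamma\uparrow1$.
\end{proof}

\begin{lemma}[\textbf{Generic weights are rigid}]\label{lem:rigid}
In the setting of Theorem~\ref{thm:generic}(b), let $\eta=1/k$ for a fixed integer $k\ge4$, and let $r=o(d)$ be a nonnegative integer. Then w.h.p.\ $F_r(\Omega,\eta)\le8\eta$.
\end{lemma}

\begin{proof}
We may assume $r\ge1$. Here $s=pd/2$. We use Warren's theorem \cite{Warren} in the form given in \cite{Alon}: a family of $l$ real quadratic polynomials in $h\le l$ variables takes at most $(16el/h)^h$ sign patterns in $\{-,0,+\}^l$. Write $6dL_{ij}=x_i^Tx_j$ with $x_i\in\R^r$. Consider the polynomials $x_i^Tx_j-t$ for $\{i,j\}\in E$ and $t\in\eta\mathbb Z\cap[-4,4]$. There are $(8k+1)s$ of them, in $pr=o(s)$ variables. So they take $e^{o(s)}$ sign patterns, and the set of patterns does not depend on the weights.

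A pattern places each $6dL_e$ either outside $[-4,4]$ or in a fixed interval of length $\eta$. If $|\xi_e+6dL_e|\le\eta|\xi_e|$, the second case holds, and $\xi_e$ lies in a fixed interval of length $7\eta$. For a fixed pattern, the latter events are independent and have probability at most $7\eta$. By Hoeffding's inequality, more than $8\eta s$ of them occur with probability at most $e^{-2\eta^2s}$. A union bound over the patterns completes the proof.
\end{proof}

\begin{proof}[Proof of part (b)]
The eigenvalues of $\Omega$ lie in $[1/2,3/2]$, and $|\Omega_e|\ge1/(6d)$ on $E$. For large $p$ we have $n\ge p/d\ge p^{9/10}$, so Lemmas~\ref{lem:A} and~\ref{lem:held} apply. Since $d\lambda\to0$, Lemma~\ref{lem:A} shows that w.h.p.\ $E_0=E$ and Step 1 passes.

We have $pd^3\lambda^4=O(d^5(\log p)^4/p)\to0$. By Lemma~\ref{lem:held}, $\|H^\perp\|_F$ and $\|\Pi H_2\|$ are $o_\PP(1)$. Also $\bL=O(d)$, so $\sigma\to0$ and Step 2 passes w.h.p. Lemma~\ref{lem:var} now gives
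\[
\hat r=O_\PP(p/n)+o_\PP(1)=o_\PP(d).
\]
Choose deterministic integers $r_p=o(d)$ with $\lfloor\hat r\rfloor\le r_p$ w.h.p.

Finally, $d\nu=O(d^{7/2}/\sqrt n)=O(d^4/\sqrt p)\to0$ and $d^2\lambda^2\to0$, so the second part of Lemma~\ref{lem:held} applies. Choose $\eta$ as in Lemma~\ref{lem:rigid} with $8\eta<q'$. Then w.h.p.\ every integer $0\le r\le\hat r$ satisfies
\[
\hF_r\le F_{r_p}(\Omega,\eta)+o_\PP(1)\le q' .
\]
All caps equal $q'$, so no rank test is required, and the algorithm returns $E_0=E$.
\end{proof}

\end{document}
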